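# The trace theorem for Sobolev homeomorphisms in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hencl, Koski and Onninen asked whether a homeomorphism of the 2-sphere that has a continuous $W^{1,q}$ extension to the ball must have a homeomorphic one. We show that the answer is yes exactly when $q=1$ or $q>2$. For $1<q\le2$, which includes the Dirichlet energy, there is a linking obstruction. The positive results follow from a pointwise gradient bound valid for every boundary homeomorphism. They extend to Lipschitz domains of any topology and, using internal distances, to a class of fractal targets.

## 1. Introduction

Let $\mathbb B\subset\mathbb R^3$ be the unit ball and $\mathbb S=\partial\mathbb B$. By Gagliardo's theorem [Ga], a continuous map $\varphi$ on $\mathbb S$ has a continuous $W^{1,q}$ extension to $\mathbb B$, $1<q<\infty$, if and only if
$$E_q(\varphi)=\iint\frac{|\varphi(x)-\varphi(y)|^q}{|x-y|^{q+1}}\,dx\,dy<\infty .$$
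In nonlinear elasticity the extension must also be injective.

**Problem** (Hencl–Koski–Onninen [HKO]). Suppose a homeomorphism $\varphi:\mathbb S\to\mathbb S$ has a continuous extension in $W^{1,q}(\mathbb B,\mathbb R^3)$, where $1\le q<\infty$. Does it have a homeomorphic extension in that class?

### Previous results

In the plane, Koski, Onninen and Xu [KOX] characterized the boundary values of $W^{1,p}$ homeomorphisms from the disc onto any Jordan domain, for $1<p<\infty$. Their criterion is Gagliardo's condition for the internal distance of the target. Koskela, Li, Zhou and Zhu [KLZZ] settled $p=1$.

In three dimensions, the best results I know are in [HKO]. There a homeomorphic $W^{1,q}$ extension is constructed when
$$\sum_k2^{k(q-3)}\sum_{Q\in\mathcal D_k}\mathcal H^1(\varphi(\partial Q))^q<\infty,\tag{1}$$
where $\mathcal D_k$ is the $k$-th generation of dyadic squares of $\mathbb S$. This requires rectifiable images of the grid lines, which $E_q(\varphi)<\infty$ does not provide. The authors also extend homeomorphisms in $W^{1,p}(\mathbb S)$ for $q<3p/2$, and leave $q=3p/2$ open.

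The recent solution of the three-dimensional Ball–Evans problem [OA] approximates a given Sobolev homeomorphism. It does not produce one from boundary data, and it is not used here.

### New results

**Theorem 1.** *The Problem has a positive answer if and only if $q=1$ or $q>2$. More precisely:*

*(a) If $2<q<\infty$, every homeomorphism $\varphi:\mathbb S\to\mathbb S$ with $E_q(\varphi)<\infty$ extends to a homeomorphism $H:\overline{\mathbb B}\to\overline{\mathbb B}$, locally bi-Lipschitz in $\mathbb B$, with*
$$\int_{\mathbb B}|DH|^q\le C_q\,(1+E_q(\varphi)).$$

*(b) There is a homeomorphism of $\mathbb S$, a smooth diffeomorphism away from one point, that has a continuous $W^{1,2}$ extension but no homeomorphic $W^{1,q}$ extension for any $q>1$.*

*(c) Every homeomorphism of $\mathbb S$ has a homeomorphic $W^{1,1}$ extension, with norm bounded by an absolute constant.*

Write $B(x,r)$ for the closed geodesic disc and $\omega_\varphi(x,r)=\operatorname{diam}\varphi(B(x,r))$. The positive parts rest on the following estimate, which assumes no regularity of $\varphi$.

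**Theorem 2.** *Every homeomorphism $\varphi:\mathbb S\to\mathbb S$ extends to a homeomorphism $H$ of $\overline{\mathbb B}$, locally bi-Lipschitz in $\mathbb B$, such that $\int_{\mathbb B}|DH|\le C$ and*
$$|DH((1-t)x)|\le C\sup_{r\ge t}\frac{\omega_\varphi(x,r)}r\qquad\text{for a.e. }(x,t)\in\mathbb S\times(0,1).\tag{2}$$
*Here $C$ is absolute. Consequently, for $1<q<\infty$,*
$$\int_{\mathbb B}|DH|^q\le C_q\int_{\mathbb S}\int_0^\infty\Big(\frac{\omega_\varphi(x,r)}r\Big)^q\,dr\,dx.\tag{3}$$

In particular, length can be replaced by diameter in (1).

**Corollary 3.** *Let $\varphi$ be a homeomorphism of $\mathbb S$.*

*(a) If $\varphi\in W^{1,p}(\mathbb S)$, $1\le p<\infty$, then $\varphi$ has a homeomorphic extension in $W^{1,3p/2}$.*

*(b) If $\varphi$ preserves orientation, it has a homeomorphic extension that is locally bi-Lipschitz in $\mathbb B$ and has integrable inner distortion if and only if $E_3(\varphi^{-1})<\infty$.*

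**Theorem 4.** *Let $X,Y\subset\mathbb R^3$ be bounded Lipschitz domains, and let $\varphi:\partial X\to\partial Y$ be the restriction of a homeomorphism $\overline X\to\overline Y$. Then $\varphi$ has a homeomorphic $W^{1,1}$ extension. For $2<q<\infty$, it has a homeomorphic $W^{1,q}$ extension if and only if $E_q(\varphi)<\infty$.*

The last result is a three-dimensional counterpart of [KOX]. Let $d_Y(y,y')$ be the infimum of the lengths of curves joining $y$ to $y'$ in $\overline Y$. Call a bounded domain $Y$ an *inner quasiball* if $d_Y$ is finite and some homeomorphism $\Psi:\overline{\mathbb B}\to\overline Y$ with $\Psi(\mathbb B)=Y$ is quasisymmetric as a map into $(\overline Y,d_Y)$. Examples include all images of $\mathbb B$ under quasiconformal maps of $\mathbb R^3$.

**Theorem 5.** *Let $Y$ be an inner quasiball and $\varphi:\mathbb S\to\partial Y$ a homeomorphism. Then $\varphi$ has a homeomorphic $W^{1,1}$ extension. For $2<q<\infty$, it has a homeomorphic $W^{1,q}$ extension if and only if*
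$$\int_{\mathbb S}\int_{\mathbb S}\frac{d_Y(\varphi(x),\varphi(y))^q}{|x-y|^{q+1}}\,dx\,dy<\infty.\tag{4}$$

### Method

We place the dyadic grids in the target. Two rounds of harmonic replacement give a sharp gradient bound over a neighbourhood of each grid. We then nearly collapse the complementary cells, so that uncontrolled isotopies inside them cost almost nothing.

Harmonic replacement on preimages of target cells is an idea of Iwaniec, Kovalev and Onninen [IKO]. Suppressing uncontrolled fillings by a map of the target also occurs in [OA]. Linking numbers were applied to Sobolev homeomorphisms by Hencl and Malý [HM].

## 2. A controlled isotopy

Let $M$ be a closed connected smooth Riemannian surface. Let $\Sigma$ be a closed surface that is a union of two-dimensional faces of $[0,1]^N$, with the Euclidean distance. For Theorems 1 and 2, take $M=\mathbb S$ and $\Sigma=\partial[0,1]^3$. Constants in this section depend only on $M$ and $\Sigma$.

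Fix a homeomorphism $\varphi:M\to\Sigma$. Put $\varepsilon_j=2^{-j}$ and
$$t_j(x)=\max\{r:\omega_\varphi(x,r)\le10^{-5}\varepsilon_j\}.$$
The function $t_j$ is positive, 1-Lipschitz and at most $\operatorname{diam}M$. Also $t_{j+1}\le t_j$, and by continuity
$$\omega_\varphi(x,t_j(x))=10^{-5}\varepsilon_j.\tag{5}$$

**Proposition 6.** *There are homeomorphisms $f_s:M\to\Sigma$, $s\ge4$, such that $(x,s)\mapsto(f_s(x),s)$ is locally bi-Lipschitz and, for $j\le s\le j+1$,*
$$|f_s-\varphi|\le C\varepsilon_j,\qquad|\partial_sf_s|\le C\varepsilon_j,\qquad|D_xf_s(x)|\le C\frac{\varepsilon_j}{t_j(x)}.\tag{6}$$
*The derivative bounds hold almost everywhere.*

We use three classical planar theorems. They transfer to $M$ through isothermal charts, and every closed topological disc in $M$ lies in such a chart.

- **Radó–Kneser–Choquet** [Du, Ch. 3]. The harmonic extension of a homeomorphism from the boundary of a Jordan domain onto the boundary of a bounded convex planar domain is a homeomorphism of the closures and a diffeomorphism of the interiors.
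- **Beurling's estimate** [GM, Ch. III]. For each $\beta>0$ there is $c\in(0,1)$ with the following property. If $0<r\le\operatorname{diam}M$ and the boundary of a Jordan domain $\Omega$ meets $B(x,cr)$, then $\partial\Omega\setminus B(x,r)$ has harmonic measure at most $\beta$ at every point of $\Omega\cap B(x,cr)$.
- **Tukia's theorem** [Tu]. A bi-Lipschitz embedding of the unit circle in the plane extends to a bi-Lipschitz homeomorphism of the plane.

### 2.1. Grids

Two adjacent faces of $\Sigma$ unfold to a planar rectangle. We use these flat coordinates, which change distances by a factor of at most $\sqrt2$.

Let $A_k$ be the set of odd multiples of $\varepsilon_k$ in $(0,1)$. Put $a_k=\varepsilon_k/100$ and $d_k(y)=\min_i\operatorname{dist}(y_i,A_k)$. Define subsets of $\Sigma$ by
$$G_k=\{d_k=0\},\qquad N_k=\{d_k\le a_k/2\},\qquad N_k^+=\{d_k<a_k\}.$$

A *node* is a point $p$ in the interior of a face such that, for some $l$, one of its two free coordinates lies in $A_l$ and the other in $A_l\cup A_{l-1}$. Let $V_p$ be the closed axis-parallel square centred at $p$ with half-side $10a_l$. We say that $V_p$ has *level $k$* if $p\in G_k$. In that case $l\in\{k,k+1\}$, so the half-side is at least $5a_k$. A square may have two levels.

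For $k\ge2$, the nodes on $G_k$ cut it into flat segments of length $\varepsilon_k/2$ or $\varepsilon_k$. To a segment $[0,\ell]\times\{0\}$ we associate the *rectangle of level $k$*
$$[2a_k,\ell-2a_k]\times[-a_k,a_k].$$
Its short sides lie inside the squares at the two ends of the segment. These sets have the following properties.

- **(G1)** The distinct squares of levels $k$ and $k+1$ are pairwise disjoint. So are the rectangles of these levels.
- **(G2)** The interiors of the squares and rectangles of level $k$ cover $N_k^+$. The rectangles of level $k$ lie in $\overline{N_k^+}$, and their long sides miss $N_k^+$.
- **(G3)** A square of level $k\pm1$ that meets $\overline{N_k^+}$ also has level $k$. Rectangles of level $k\pm1$ miss $N_k^+$.

Property (G2) is immediate. For the others it suffices to look in one face. The nodes on $G_k\cup G_{k+1}$ lie in a lattice of mesh $25a_k$, and their squares have half-side at most $10a_k$. A node on $G_{k\pm1}\setminus G_k$ has $d_k\ge25a_k$, and its square has half-side at most $20a_k$.

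Finally, let $|k'-k|\le1$. Distinct parallel lines of $G_k$ and $G_{k'}$ are at least $50a_k$ apart, and perpendicular ones cross at a node. Hence a rectangle of level $k'$ stays at distance at least $2a_{k'}$ from the perpendicular lines of $G_k$. We have $2a_{k'}\ge a_k$, with strict inequality if $k'\le k$. This proves (G1) and (G3).

### 2.2. Harmonic replacement

Let $f:M\to\Sigma$ be a homeomorphism and $K$ one of our squares or rectangles. *Replacement over $K$* means replacing $f$ on $f^{-1}(K)$ by the harmonic extension of its boundary values, in flat coordinates. By Radó–Kneser–Choquet, the result is a homeomorphism. The inverse changes only in $\operatorname{int}K$, and its new restriction to $K$ is determined by the old one.

For $j\ge2$, define two homeomorphisms:

- $g_j$ is obtained from $\varphi$ by replacement over all squares of levels $j$ and $j+1$;
- $h_j$ is obtained from $g_j$ by replacement over all rectangles of levels $j$ and $j+1$.

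Then $|h_j-\varphi|\le2\varepsilon_j$. For $j\ge3$, (G3) gives $g_{j-1}^{-1}=g_j^{-1}$ on $\overline{N_j^+}$. In both constructions, the only rectangles meeting $N_j^+$ are those of level $j$, and these lie in $\overline{N_j^+}$. Therefore
$$h_{j-1}^{-1}=h_j^{-1}\quad\text{on }N_j^+.\tag{7}$$

**Lemma 7.** *Let $\tilde f$ be obtained from $f$ by replacement over disjoint squares or rectangles of flat diameter at most $Lb$. If $0<r\le\operatorname{diam}M$ and $\omega_f(x,r)\le b$, then $\omega_{\tilde f}(x,cr)\le5b$ for some $c=c(L,M)>0$.*

*Proof.* Take $c_1$ from Beurling's estimate with $\beta=1/(2L)$. If $B(x,c_1r)$ lies in a single open replacement domain, the claim follows from the interior gradient estimate for harmonic functions.

Otherwise, let $y\in B(x,c_1r)$. Either $\tilde f(y)=f(y)$, or $y$ lies in a replacement domain whose boundary contains a point $z\in B(x,c_1r)$. In the second case, integration against harmonic measure gives
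$$|\tilde f(y)-f(z)|\le\sqrt2\,b+\beta Lb\le2b.$$
Thus $\tilde f(B(x,c_1r))$ lies within distance $2b$ of $f(B(x,r))$. ∎

The next lemma is the main estimate. It needs no control on the shape of the replacement domains.

**Lemma 8.** *Let $k\in\{j,j+1\}$. Then $h_j^{-1}$ is locally bi-Lipschitz on $N_k^+$, and*
$$|Dh_j(x)|\le C\varepsilon_k/t_k(x)\qquad\text{for a.e. }x\in h_j^{-1}(N_k).$$

*Proof.* Write $g=g_j$, $h=h_j$ and $a=a_k$. Near a short side of a rectangle $R$ of level $k$, use flat coordinates $(u,v)$ centred at the adjacent node $p$. Choose them so that the side is $\{2a\}\times[-a,a]$ and $R\subset\{u\ge2a\}$. Recall that $V_p\supset[-5a,5a]^2$.

*The bi-Lipschitz property.* Away from the short sides, $h^{-1}$ is a local diffeomorphism on $N_k^+$ by (G2) and (G3). Near an interior point of a short side, $g^{-1}$ is a diffeomorphism, and $h\circ g^{-1}$ is the identity for $u\le2a$.

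On the other side, $h-g$ is harmonic and vanishes on a smooth boundary arc, so $h\circ g^{-1}$ is smooth up to $u=2a$. There its $v$-derivative is $(0,1)$. The harmonic function $u\circ h$ attains its minimum on that arc, so Hopf's lemma gives $\partial_u(u\circ h\circ g^{-1})>0$. Hence $h\circ g^{-1}$ is locally bi-Lipschitz across the side.

*The gradient bound.* Fix $x$ with $h(x)\in N_k$. Discarding a null set, assume $h(x)$ is not on a short side. By (5) and two applications of Lemma 7, there is $r=c\,t_k(x)$ such that
$$\omega_g(x,2r)\le a/40,\qquad\omega_h(x,2r)\le a/40.\tag{8}$$
Put $B=B(x,r)$, so that $h(B)\subset N_k^+$. We must show that $|Dh(x)|\le Ca/r$.

Suppose first that $h(B)$ meets no short side of a rectangle of level $k$. By (G1)–(G3), it either lies inside one rectangle, or misses all rectangles and lies inside one square. In both cases $h$ is harmonic on $B$, and the bound follows from (8).

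Now suppose that $z\in B$ and $h(z)=g(z)$ lies on a short side of $R$. By (8), $g(B(x,2r))\subset\operatorname{int}V_p$. So $g$ is harmonic on $B(x,2r)$, and
$$|Dg|\le Ca/r\quad\text{on }B.\tag{9}$$
No other rectangle is within distance $a/40$ of $h(z)$. Thus, if $h(x)\notin R$, then $h=g$ near $x$ and we are done.

It remains to treat $x\in\Omega:=g^{-1}(\operatorname{int}R)$. Both $g$ and $h$ are harmonic in
$$\Omega'=g^{-1}\big((2a,4a)\times(-a,a)\big).$$
On $\partial\Omega'$ they agree, except where $u\circ g=4a$. There $|h-g|\le\operatorname{diam}R\le100a$. Since $|h-g|$ is subharmonic,
$$|h-g|\le50\,(u\circ g-2a)\quad\text{in }\Omega'.\tag{10}$$

Let $d=\operatorname{dist}(x,\partial\Omega)\le r$, attained at $z'$. By (8) and (G2), the point $g(z')=h(z')$ lies on the same short side, so $u(g(z'))=2a$. By (8), the open disc of radius $d$ about $x$ lies in $\Omega'$. On this disc, (9) and (10) give $|h-g|\le Cad/r$. The interior gradient estimate yields $|D(h-g)(x)|\le Ca/r$. Together with (9), this proves the lemma. ∎

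### 2.3. Proof of Proposition 6

*Filling the cells.* The closures of the components of $\Sigma\setminus(N_j\cup N_{j+1})$ are disjoint polygonal discs of diameter at most $C\varepsilon_j$. Each is a flat rectangle or a union of small squares around a vertex of $\Sigma$.

By Lemma 8 and compactness, $h_j^{-1}$ is bi-Lipschitz on $N_j\cup N_{j+1}$. For each complementary disc $P$, Tukia's theorem extends $h_j^{-1}|_{\partial P}$ to a bi-Lipschitz homeomorphism $P\to h_j^{-1}(P)$. Gluing these finitely many maps gives a bi-Lipschitz homeomorphism $F_j:M\to\Sigma$ with
$$F_j^{-1}=h_j^{-1}\ \text{ on }N_j\cup N_{j+1},\qquad|F_j-\varphi|\le C\varepsilon_j.$$
We need no bound on its bi-Lipschitz constant.

*Collapsing the cells.* Let $\lambda_k:[0,1]\to[0,1]$ be the piecewise affine function with $\lambda_k(0)=0$, slope $200$ within distance $a_k/2$ of $A_k$, and slope $0$ elsewhere. It fixes all multiples of $\varepsilon_k$.

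Applying $\lambda_k$ to every coordinate defines a 200-Lipschitz map $\Lambda_k:\Sigma\to\Sigma$ with $|\Lambda_k-\mathrm{id}|\le C\varepsilon_k$. This map is constant on each component of $\Sigma\setminus N_k$. Lemma 8 therefore gives
$$|D(\Lambda_k\circ F_j)|\le C\varepsilon_k/t_k\quad\text{a.e. on }M,\qquad k=j,j+1.\tag{11}$$

*Joining $F_{j-1}$ to $F_j$.* Let $j\ge3$. By (7), the bi-Lipschitz map $\psi=F_j\circ F_{j-1}^{-1}$ is the identity on $N_j$. Hence it preserves each disc complementary to $N_j$.

Identify such a disc with the unit disc by a bi-Lipschitz map, and apply the Alexander trick. That is, put $\psi_\sigma(z)=\sigma\psi(z/\sigma)$ for $|z|<\sigma$, and $\psi_\sigma(z)=z$ otherwise. The resulting maps $\psi_\sigma$ of $\Sigma$, $0\le\sigma\le1$, are uniformly bi-Lipschitz and are Lipschitz in $\sigma$.

The isotopy $F_{j,\sigma}=\psi_\sigma\circ F_{j-1}$ joins $F_{j-1}$ to $F_j$. It moves image points only within components of $\Sigma\setminus N_j$, so
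$$\Lambda_j\circ F_{j,\sigma}=\Lambda_j\circ F_{j-1},\qquad|F_{j,\sigma}-\varphi|\le C\varepsilon_j.$$

*The isotopy.* Choose $\eta_j\in(0,1)$ so small that $(x,\sigma)\mapsto\eta_jF_{j,\sigma}(x)$ is $\varepsilon_j$-Lipschitz. Put $\Lambda_j^*=(1-\eta_j)\Lambda_j+\eta_j\,\mathrm{id}$. Any convex combination of these maps applies one increasing bi-Lipschitz homeomorphism of $[0,1]$ to all coordinates. It is therefore a bi-Lipschitz homeomorphism of $\Sigma$.

For $j\ge4$ and $0\le\sigma\le1$, define
$$\begin{aligned}
f_{j+\sigma/2}&=\big((1-\sigma)\Lambda_{j-1}^*+\sigma\Lambda_j^*\big)\circ F_{j-1},\\
f_{j+(1+\sigma)/2}&=\Lambda_j^*\circ F_{j,\sigma}=(1-\eta_j)\,\Lambda_j\circ F_{j-1}+\eta_jF_{j,\sigma}.
\end{aligned}$$
The formulas agree at the endpoints. On bounded intervals of $s$, the maps $f_s$ are uniformly bi-Lipschitz and Lipschitz in $s$.

The first two bounds in (6) follow from the displacement bounds above and the choice of $\eta_j$. The third follows from (11), the choice of $\eta_{j-1}$ and $\eta_j$, and $t_j\le t_{j-1}\le\operatorname{diam}M$. ∎

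## 3. Proof of Theorem 2

Identify $\partial[0,1]^3$ with the target sphere by a fixed bi-Lipschitz map. Proposition 6 then gives homeomorphisms $f_s$ of $\mathbb S$ satisfying (6), and (5) becomes $\omega_\varphi(x,t_j(x))\asymp\varepsilon_j$.

Fix $\theta\in[\frac12,1)$. Here we need only $\theta=\frac12$; other values are used for Theorem 5. For $j\ge4$, put
$$\tau_j(x)=\tfrac1{10}\min_{4\le i\le j}\theta^{j-i}t_i(x).\tag{12}$$
These functions are positive and 1-Lipschitz. They satisfy $\tau_j\le t_j$, $\tau_{j+1}\le\theta\tau_j$ and $\tau_4<\frac12$.

Let $\tau(x,s)$ be affine in $s$ on each $[j,j+1]$, with $\tau(x,j)=\tau_j(x)$. Let $\mu(s)$ be affine on the same intervals, with $\mu(j)=1-\varepsilon_j$ for $j\ge5$ and $\mu(4)=\eta\in(0,\frac12)$. Define
$$H\big((1-\tau(x,s))x\big)=\mu(s)f_s(x),\qquad s\ge4.$$
On the remaining core, set
$$H(rx)=\frac{\eta\,r}{1-\tau_4(x)}\,f_4(x),\qquad0\le r\le1-\tau_4(x).$$
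Choose $\eta$ so small that $|DH|\le1$ on the core.

The map $H$ is a locally bi-Lipschitz bijection of $\mathbb B$. Since $\min\tau_j>0$ for every $j$, the parameter $s$ tends to infinity uniformly at the boundary. Also $f_s\to\varphi$ uniformly. Thus $H$ extends by $\varphi$ to a continuous bijection of $\overline{\mathbb B}$, hence to a homeomorphism.

Consider the *layer $j$*, where $\tau_{j+1}(x)\le t\le\tau_j(x)$. There $|D_x\tau|\le1$ and $|\partial_s\tau|\ge(1-\theta)\tau_j$. So $s$, as a function of $(x,t)$, has gradient at most $C_\theta/\tau_j(x)$. By (6) and $|\mu'|\le C\varepsilon_j$,
$$|DH((1-t)x)|\le C_\theta\,\frac{\varepsilon_j}{\tau_j(x)}\quad\text{a.e. in layer }j.\tag{13}$$
The layer has thickness at most $\tau_j(x)$, so it contributes at most $C\varepsilon_j$ to $\int|DH|$. This proves the $W^{1,1}$ bound, and with it Theorem 1(c).

Take $\theta=\frac12$, and let $i$ attain the minimum in (12). Then $t\le t_i(x)$ and
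$$\frac{\varepsilon_j}{\tau_j(x)}=\frac{10\,\varepsilon_i}{t_i(x)}\le C\,\frac{\omega_\varphi(x,t_i(x))}{t_i(x)}.$$
This proves (2) in the layers. In the core it follows by taking $r=\pi$.

Finally, every nondecreasing function $\omega\ge0$ satisfies
$$\int_0^\infty\sup_{r\ge t}\Big(\frac{\omega(r)}r\Big)^qdt\le C_q\int_0^\infty\!\!\int_t^\infty\frac{\omega(r)^q}{r^{q+1}}\,dr\,dt=C_q\int_0^\infty\Big(\frac{\omega(r)}r\Big)^qdr.\tag{14}$$
This gives (3). ∎

## 4. Proofs of Theorem 1(a) and Corollary 3

For $q>2$, it is shown in [HKO] that $E_q(\varphi)<\infty$ is equivalent to the finiteness of a dyadic form of the integral in (3). We need a quantitative version that also allows metric targets.

Let $\varphi$ be a continuous map from $M$ to a metric space with distance $d$. Define $E_q(\varphi)$ using $d$, and put
$$\omega^*(x,r)=\min_{r\le\rho\le2r}\operatorname{diam}\varphi(\partial B(x,\rho)).$$
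Fix $r_*>0$ such that $32r_*$ is less than the injectivity radius of $M$.

**Lemma 9.** *If $q>2$, then*
$$\int_M\int_0^{r_*}\Big(\frac{\omega^*(x,r)}r\Big)^q\,dr\,dx\le C_{q,M}\,E_q(\varphi).$$

*Proof.* Let $m(y,t)$ be the average of $d(\varphi(z),\varphi(z'))$ over $z,z'\in B(y,t)$. By Jensen's inequality and Fubini's theorem,
$$\int_M\int_0^{16r_*}(m(y,t)/t)^q\,dt\,dy\le CE_q(\varphi).\tag{15}$$

Let $\Gamma=\partial B(x,\rho)$ with $r\le\rho\le2r$, and put $r_k=2^{3-k}r$. Given $y,y'\in\Gamma$, average the triangle inequality along the chains of discs $B(y,r_k)$ and $B(y',r_k)$. Since $B(y',r_1)\subset B(y,r_0)$, we obtain
$$\operatorname{diam}\varphi(\Gamma)\le C\sum_{k\ge0}\max_\Gamma m(\cdot,r_k).$$

We have $m(y,r_k)\le Cm(z,2r_k)$ for $z\in B(y,r_k)$. For $y\in\Gamma$, the set $\Gamma\cap B(y,r_k)$ has length at least $cr_k$. Hence
$$\max_\Gamma m(\cdot,r_k)^q\le\frac C{r_k}\int_\Gamma m(\cdot,2r_k)^q.$$
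Averaging over $\rho\in[r,2r]$ gives
$$\omega^*(x,r)\le C\sum_{k\ge0}\Big(\frac{2^k}{r^2}\int_{B(x,2r)}m(y,2^{4-k}r)^q\,dy\Big)^{1/q}.$$

Substitute $t=2^{4-k}r$ and use (15). The $k$-th term has norm at most $C2^{k(2-q)/q}E_q(\varphi)^{1/q}$ in $L^q(r^{-q}\,dr\,dx)$. These norms are summable because $q>2$. ∎

**Proof of Theorem 1(a).** We estimate the right side of (3). The range $r>r_*$ contributes at most $C_q$.

Let $r\le r_*$. If $\omega^*(x,r)\ge\frac14$, then $\omega_\varphi(x,r)\le8\omega^*(x,r)$. Otherwise, for the minimizing $\rho$, the Jordan curve $\varphi(\partial B(x,\rho))$ lies in a cap of diameter at most $2\omega^*(x,r)<\frac12$. Then $\varphi(B(x,\rho))$ either lies in this cap or contains its complement. In the first case $\omega_\varphi(x,r)\le2\omega^*(x,r)$. In the second case, call $(x,r)$ *exceptional*.

By Lemma 9, the nonexceptional pairs contribute at most $C_qE_q(\varphi)$.

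Let $p_i=\varphi^{-1}(e_i)$, where $e_1,e_2,e_3$ is the standard basis. Let $\delta$ be the least distance between two of the $p_i$. If $(x,r)$ is exceptional, then $B(x,2r)$ contains two of these points. So $r\ge\delta/4$, and for each $r$ the exceptional $x$ form a set of area at most $Cr^2$. Their contribution is at most
$$C_q\int_{\delta/4}^1r^{2-q}\,dr.$$

- If $q<3$, this is bounded independently of $\delta$.
- If $q>3$, it is at most $C_q\delta^{3-q}\le C_qE_q(\varphi)$. Here we use the fractional Morrey inequality $|\varphi(x)-\varphi(y)|^q\le C_q|x-y|^{q-3}E_q(\varphi)$.
- If $q=3$, both $E_3(\varphi)$ and $\int|DH|^3$ are invariant under precomposition with Möbius automorphisms of $\mathbb B$. We may therefore arrange $p_i=e_i$ before constructing $H$. ∎

**Proof of Corollary 3.** (a) Put $q=3p/2$. If $p>4/3$, then $q>2$. The embedding $W^{1,p}(\mathbb S)\subset W^{1-1/q,q}(\mathbb S)$ from [ST] lets us apply Theorem 1(a).

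Let $p\le4/3$. For small $r$ there are no exceptional pairs, and integration over circles gives
$$\omega_\varphi(x,r)\le\frac Cr\int_{B(x,2r)}|D\varphi|.$$
Since $\omega_\varphi\le2$, it follows that $\int\omega_\varphi^q\,dx\le C\int\omega_\varphi^p\,dx\le Cr^p\|D\varphi\|_p^p$. As $q-p<1$, the right side of (3) is finite.

(b) For an orientation-preserving locally bi-Lipschitz homeomorphism $f$ of $\mathbb B$, the inner distortion is $K_I=|\operatorname{adj}Df|^3/J_f^2$. A change of variables gives $\int K_I=\int|Df^{-1}|^3$. Now apply Theorem 1(a) and Gagliardo's theorem to $\varphi^{-1}$. ∎

## 5. The counterexample: proof of Theorem 1(b)

We work in the half-space $\mathbb H=\mathbb C\times[0,\infty)$, with coordinates $(z,t)$, and use the Hilbert–Schmidt norm. The example consists of Dehn twists around long thin domains. Such a twist has small trace energy, but it forces every homeomorphic extension to stretch many short arcs.

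### 5.1. Twists of small energy

The next lemma uses Douglas's classical observation that the conformal parametrization of a planar Jordan curve has energy proportional to the enclosed area.

**Lemma 10.** *Let $\Delta\subset\mathbb C$ be a smooth Jordan domain and $\beta>0$. There is a smooth Dehn twist $T$ of $\mathbb C$, supported in a collar annulus $A\subset\overline\Delta$ of $\partial\Delta$ that lies within distance $\beta$ of $\partial\Delta$, with the following property. The map $T-\mathrm{id}$ has a smooth extension $U:\mathbb H\to\mathbb C$, supported in $\overline\Delta\times[0,\beta]$, such that*
$$|U|\le\operatorname{diam}\Delta,\qquad\int_{\mathbb H}|DU|^2\le3\operatorname{area}(\Delta)\operatorname{length}(\partial\Delta).$$

*Proof.* Let $\Phi:\overline{\mathbb D}\to\overline\Delta$ be a Riemann map. It is a smooth diffeomorphism up to the boundary. On the closed upper half-plane put $W_0(\zeta)=(\zeta-i)/(\zeta+i)$. For every $\vartheta$, the conformal map $\zeta\mapsto\Phi(e^{i\vartheta}W_0(\zeta))$ has Dirichlet energy $2\operatorname{area}(\Delta)$.

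Take a smooth cutoff $0\le\chi\le1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For large $R$, put $W=W_0$ on $|\zeta|\le R$, and
$$W=\exp\big(\chi(|\zeta|/R)\log W_0\big)\quad\text{on }|\zeta|\ge R,$$
using the principal branch. Then $|W|\le1$, and $W=1$ for $|\zeta|\ge2R$. On the real axis, $W$ is unimodular and winds once around the circle.

The energy of $W$ on $|\zeta|\ge R$ is $O(R^{-2})$. Since $\Phi'$ is bounded, we can fix $R$ so that
$$\int|\nabla_\zeta\,\Phi(e^{i\vartheta}W)|^2\le\tfrac52\operatorname{area}(\Delta)\quad\text{for every }\vartheta.\tag{16}$$
Translate $W$ horizontally so that $W-1$ is supported in $\{\operatorname{Re}\zeta<0\}$.

Put $b(\vartheta)=|\Phi'(e^{i\vartheta})|$. For small $\delta>0$, use coordinates $(\vartheta,\zeta)$, with $\zeta=\zeta_1+i\zeta_2$, given by
$$P(\vartheta,\zeta)=\big(\Phi(w),\,\delta b(\vartheta)\zeta_2\big),\qquad w=(1+\delta\zeta_1)e^{i\vartheta}.$$
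Here $\zeta$ ranges over a fixed rectangle containing the support of $W-1$. Define
$$U(P(\vartheta,\zeta))=\Phi(wW(\zeta))-\Phi(w),$$
and put $U=0$ elsewhere. Then $T=\mathrm{id}+U(\cdot,0)$ is conjugate by $\Phi$ to the Dehn twist $w\mapsto wW((|w|-1)/\delta)$.

As $\delta\to0$, the vectors $\partial_\vartheta P/b$, $\partial_{\zeta_1}P/(\delta b)$ and $\partial_{\zeta_2}P/(\delta b)$ converge uniformly to an orthonormal frame. The derivative $\partial_\vartheta(U\circ P)$ stays bounded. Hence
$$\int_{\mathbb H}|DU|^2\longrightarrow\int_0^{2\pi}b(\vartheta)\int|\nabla_\zeta\,\Phi(e^{i\vartheta}W)|^2\,d\zeta_1\,d\zeta_2\,d\vartheta.$$
Since $\int b\,d\vartheta=\operatorname{length}(\partial\Delta)$, the lemma follows from (16) for small $\delta$. ∎

Fix an integer $m\ge1$, and now put $w=1/m$. Choose a smooth convex domain $\Delta_0$ with
$$[-2,2]\times[0,w]\subset\overline{\Delta_0}\subset[-3,3]\times[0,w].$$
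Let $\Delta_k=\Delta_0+3kwi$ for $0\le k<m$. Apply Lemma 10 to each $\Delta_k$ with $\beta=w/10$. Let $T_m$ be the product of these disjointly supported twists, and let $U_m$ be the sum of the extensions. Then $U_m$ is supported in $[-3,3]^2\times[0,1]$, and
$$|U_m|\le7,\qquad\int|DU_m|^2\le m\cdot3\cdot6w\cdot14=252.\tag{17}$$

### 5.2. The linking obstruction

**Lemma 11.** *Let $q>1$. Let $H$ be a homeomorphism of $\mathbb H$, of class $W^{1,q}$ on bounded sets, that equals $T_m$ on $[-3,3]^2\times\{0\}$. Then*
$$\int_{[-3,3]^2\times[0,1]}|DH|^q\ge8^{-q}m^{q-1}.$$

*Proof.* Fix $k$, $\xi\in(\frac12,1)$ and $\rho\in(\frac w4,\frac w2)$. Let $\alpha_\pm$ be the upper semicircle of radius $\rho$ centred at $(\pm\xi+3kwi,0)$ in the vertical plane $\{\operatorname{Re}z=\pm\xi\}$. Let $I_\pm$ be its diameter, oriented so that $\alpha_\pm+I_\pm$ is a closed curve. Each $I_\pm$ joins the two complementary components of the twisting annulus $A$ of $\Delta_k$. Its endpoints are fixed by $T_m$.

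*Claim: at least one of the arcs $H(\alpha_\pm)$ meets $\{\operatorname{Re}z=0\}$.*

Suppose not, so that $H(\alpha_\pm)\subset\{\pm\operatorname{Re}z>0\}$. The curves $\alpha_\pm+I_\pm$ bound disjoint half-discs. Since $H$ is injective, their images $H(\alpha_\pm)+T_m(I_\pm)$ bound disjoint discs, and so have linking number zero in $\mathbb R^3$.

Deform $H(\alpha_\pm)$ linearly to $\alpha_\pm$. Apart from their fixed endpoints, the moving arcs stay in the disjoint convex sets $\{\pm\operatorname{Re}z>0,\ t>0\}$. Next deform $T_m(I_+)$ linearly to the reflection of $\alpha_+$ in $\{t=0\}$. After the initial time, the interior of this moving arc lies in $\{t<0\}$.

The two closed curves remain disjoint throughout. Thus the full round circle $\Gamma\supset\alpha_+$ has linking number zero with
$$\alpha_-+T_m(I_-)=(\alpha_-+I_-)+\big(T_m(I_-)-I_-\big).$$
The first cycle on the right lies in a plane parallel to that of $\Gamma$, so it does not link $\Gamma$. By the definition of a Dehn twist, the second is homologous to $\pm\partial\Delta_k$ in $A\cup I_-$, a set disjoint from $\Gamma$. But $\partial\Delta_k$ crosses the flat disc bounded by $\Gamma$ exactly once, transversally. The linking number is therefore $\pm1$. This contradiction proves the claim.

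By the claim, the lengths of $H(\alpha_+)$ and $H(\alpha_-)$ sum to at least $2\xi\ge1$. Let $Z$ be the union of all the semicircles as $k$, $\xi$ and $\rho$ vary. The map $H$ is absolutely continuous on almost every one of them. Cylindrical coordinates give
$$\int_Z|DH|\ge m\cdot\frac12\cdot\frac w4=\frac18,\qquad|Z|=m\cdot\frac{3\pi}{32}w^2<\frac1m.$$
Hölder's inequality completes the proof. ∎

### 5.3. The example

For $n\ge1$, put $r_n=2^{-n}/10$, $m_n=2^{n^2}$ and $S_n(z,t)=(2^{-n}+r_nz,\,r_nt)$. The boxes $S_n([-3,3]^2\times[0,1])$ are disjoint and shrink to the origin. Define
$$U=\sum_nr_n\,U_{m_n}\circ S_n^{-1},\qquad\varphi(z)=z+U(z,0).$$
Then $\varphi$ is a compactly supported homeomorphism of $\mathbb C$ and a smooth diffeomorphism away from $0$.

By (17), $U$ is continuous and $\int|DU|^2\le252\sum r_n^3<\infty$. Thus $(z,t)\mapsto(z+U(z,t),t)$ is a continuous extension of $\varphi$. It is $W^{1,2}$ on bounded sets and is the identity outside a compact set.

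Suppose that a homeomorphism $H$ of $\mathbb H$ extends $\varphi$ and is $W^{1,q}$ on bounded sets for some $q>1$. Applying Lemma 11 to $S_n^{-1}\circ H\circ S_n$ gives
$$\int_{[-1,1]^2\times[0,1]}|DH|^q\ge8^{-q}\,r_n^3\,2^{(q-1)n^2}\longrightarrow\infty,$$
a contradiction.

Finally, conjugate by a Möbius map from $\mathbb H\cup\{\infty\}$ onto $\overline{\mathbb B}$. This map is bi-Lipschitz on bounded subsets of $\mathbb H$, so both conclusions pass to the ball. This proves Theorem 1(b) and completes the proof of Theorem 1. ∎

## 6. Other domains

We use two approximation theorems of Tukia and Väisälä, which build on Sullivan's work [TV, §§4 and 7]. Let $X,Y$ be proper subdomains of $\mathbb R^3$.

- **(A1)** If a homeomorphism $X\to Y$ is locally bi-Lipschitz near a relatively closed set $Z\subset X$, then some locally bi-Lipschitz homeomorphism $X\to Y$ agrees with it on $Z$.
- **(A2)** Every quasiconformal homeomorphism $X\to Y$ lies within quasihyperbolic distance $1$ of a homeomorphism $X\to Y$ that is bi-Lipschitz for the quasihyperbolic metrics. The quasihyperbolic metric of $X$ is $|dx|/\operatorname{dist}(x,\partial X)$.

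### Proof of Theorem 4

Necessity is Gagliardo's theorem. For sufficiency we may assume that $X$ and $Y$ are smooth, because the closure of a bounded Lipschitz domain is bi-Lipschitz equivalent to that of a smooth domain [BZ, §5].

Every component of $\partial Y$ is bi-Lipschitz equivalent to a surface $\Sigma$ as in Section 2. To see this, triangulate it, realize the triangulation as a subcomplex of the standard simplex in $\mathbb R^N$, and apply $y\mapsto y/\max_iy_i$. So Proposition 6 applies on each boundary component.

Choose smooth collars $\partial X\times[0,1]$ and $\partial Y\times[0,1]$. Define $\tau$ as in Section 3 with $\theta=\frac12$, decreasing the factor $\frac1{10}$ if necessary so that $\tau_4<\frac12$. Put
$$H(x,\tau(x,s))=(f_s(x),2^{-s}),\qquad H(x,0)=(\varphi(x),0).$$
This is a homeomorphism between closed collars, and it satisfies the bound (13).

Stretching along the collar lines identifies the two complementary cores with $\overline X$ and $\overline Y$. Under this identification, the map between their boundaries is $f_4$. It is isotopic to $\varphi$, which extends by hypothesis. Inserting the isotopy in a collar shows that $f_4$ extends too. Thus $H$ extends to a homeomorphism $\overline X\to\overline Y$.

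By (A1), we can make $H$ locally bi-Lipschitz in $X$ without changing it on $\{t\le\tau_5(x)\}$. As in Section 3, $H\in W^{1,1}$, and the bound (2) holds near $\partial X$.

For all sufficiently small $r$, the set $\varphi(B(x,2r))$ lies in one of finitely many bi-Lipschitz charts. A planar Jordan domain has the same diameter as its boundary, so $\omega_\varphi(x,r)\le C\omega^*(x,r)$ for such $r$. If $q>2$ and $E_q(\varphi)<\infty$, then Lemma 9 and (14) give $H\in W^{1,q}$. ∎

### Proof of Theorem 5

*Sufficiency.* Let $\Psi$ be as in the definition of an inner quasiball. A quasisymmetric map on a connected space is power quasisymmetric [He, Ch. 11]. Thus, for some $\alpha\in(0,1]$,
$$\frac{d_Y(\Psi(y),\Psi(\xi))}{d_Y(\Psi(y'),\Psi(\xi))}\le C\max(\lambda^\alpha,\lambda^{1/\alpha}),\qquad\lambda=\frac{|y-\xi|}{|y'-\xi|}.\tag{18}$$

Since $d_Y$ is locally Euclidean in $Y$, the map $\Psi$ is quasiconformal in $\mathbb B$. Let $\tilde\Psi$ be the approximation given by (A2). It satisfies
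$$|\tilde\Psi(y)-\Psi(y)|+(1-|y|)\,|D\tilde\Psi(y)|\le C\operatorname{dist}(\Psi(y),\partial Y)\tag{19}$$
almost everywhere. In particular, it has the same boundary values as $\Psi$.

Let $H_0$ be the extension of $\varphi_0=\Psi^{-1}\circ\varphi$ from Section 3, with $\theta=2^{-\alpha}$. Put $H=\tilde\Psi\circ H_0$. This is a homeomorphic extension of $\varphi$, locally bi-Lipschitz in $\mathbb B$. From now on, oscillations of $\varphi$ are measured in $d_Y$.

Let $(1-t)x$ lie in layer $j$. Put $y=H_0((1-t)x)$ and $\xi=\varphi_0(x)$. Then $|y-\xi|\le C\varepsilon_j$ and $1-|y|\ge\varepsilon_{j+1}$. For each $4\le i\le j$, (5) provides $x'\in B(x,t_i(x))$ with $|\varphi_0(x')-\xi|\ge c\varepsilon_i$. By (18),
$$\operatorname{dist}(\Psi(y),\partial Y)\le d_Y(\Psi(y),\Psi(\xi))\le C\theta^{j-i}\omega_\varphi(x,t_i(x)).$$
Combining this with (13) and (19), we get
$$|DH((1-t)x)|\le C\,\frac{\theta^{j-i}\,\omega_\varphi(x,t_i(x))}{\tau_j(x)}.$$

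Taking $i=4$ shows that layer $j$ contributes at most $C\theta^j$ to $\int|DH|$. Hence $H\in W^{1,1}$. Taking the minimizing $i$ in (12) gives (2) in the layers.

For small $r$, we have $\operatorname{diam}\varphi_0(B(x,\rho))\le2\operatorname{diam}\varphi_0(\partial B(x,\rho))$ whenever $\rho\le2r$. By (18), this gives $\omega_\varphi(x,r)\le C\omega^*(x,r)$. If (4) holds with $q>2$, then Lemma 9 and (14) show that $H\in W^{1,q}$.

*Necessity.* This is Gagliardo's argument, which uses only lengths of curves. Let $H$ be a homeomorphic $W^{1,q}$ extension, and put $G(x,t)=|DH((1-t)x)|$. Let $\gamma_v$ be the geodesic of $\mathbb S$ with unit initial vector $v$. For almost every $v$ and $r\in(0,\frac12)$,
$$d_Y\big(\varphi(\gamma_v(0)),\varphi(\gamma_v(r))\big)\le\int_0^r\big[G(\gamma_v(0),t)+G(\gamma_v(t),r)+G(\gamma_v(r),t)\big]\,dt.$$

Divide by $r$ and take the norm in $L^q(dv\,dr)$. The geodesic flow preserves $dv$. Hardy's inequality bounds the first and third terms by $C\|DH\|_q$, and Jensen's inequality does the same for the second. In polar coordinates, this bounds the part of (4) near the diagonal. The rest is finite because $d_Y$ is bounded. ∎

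The present methods leave two questions open: an intrinsic description of the traces of $W^{1,q}$ homeomorphisms of $\mathbb B$ for $1<q\le2$, and the Problem in dimensions four and higher.
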